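# Exponential mixing for the 3D stochastic primitive equations with finite-rank white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional viscous primitive equations, with rotation and buoyancy, driven by an analytic deterministic force and finitely many Brownian motions. If the noise excites eleven explicit Fourier modes, then for every viscosity and every amplitude there is a unique invariant measure, and it attracts all solutions exponentially fast in total variation. The main difficulty is that no usable moment bound is known for the linearized flow. We avoid such bounds by proving a weak observability inequality on short time intervals, with a remainder so small that the associated regularized controls cancel a perturbation in finite time.

## 1. Introduction

### 1.1. Background and motivation

The primitive equations are the basic hydrostatic model of the ocean and the atmosphere. They have global strong solutions in three dimensions, by a theorem of Cao and Titi [CT], and this remains true under random forcing [GH, DGTZ]. One may therefore ask whether their long-time statistics depend on the initial state.

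For white-in-time forcing, invariant measures were constructed by Glatt-Holtz, Kukavica, Vicol and Ziane [GKVZ]. Uniqueness is known in two settings. The first is non-degenerate white noise, which forces infinitely many modes; see Dong, Zhai and Zhang [DZZ]. The second is bounded noise [Ch, Bo, BGN]. The closest result to ours is that of Boulvard, Gao and Nersesyan [BGN], who force finitely many temperature modes. Their noise is bounded, so the dynamics lives on a compact set.

White noise of finite rank is well understood for the 2D Navier–Stokes equations, after Hairer and Mattingly [HM1, HM2]. For the 2D hydrostatic system it is treated in [GMR], when sufficiently many modes are forced. To our knowledge the following question has remained open, even if the number of forced modes may depend on the viscosity.

**Problem.** *Do the 3D primitive equations driven by finitely many Brownian motions have a unique invariant measure?*

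We answer it affirmatively. Our starting point is an idea of Liu, Xiang and Zhang [LXZ1], developed for the 1D Allen–Cahn equation with localized noise and continued in [LXZ2]. They read the Malliavin matrix as a control Gramian. An observability inequality with a small remainder then shows that an explicit regularized control stabilizes the linearized equation.

### 1.2. Main result

Write points of $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ as $(x,z)$ with $x\in\mathbb T^2$. The operators $\nabla$ and $\operatorname{div}$ act in $x$, while $\Delta$ is the full Laplacian. We put $(a_1,a_2)^\perp=(-a_2,a_1)$. The horizontal velocity $v$, vertical velocity $w$, temperature $\theta$ and pressure $p$ satisfy

$$
\begin{cases}
\partial_tv-\nu\Delta v+(v\cdot\nabla)v+w\partial_zv+f_0v^\perp+\nabla p=(F+G\dot\beta)_v,\\
\partial_t\theta-\kappa\Delta\theta+v\cdot\nabla\theta+w\partial_z\theta=(F+G\dot\beta)_\theta,\\
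\partial_zp=-\theta,\qquad \operatorname{div}v+\partial_zw=0 .
\end{cases}\tag{1.1}
$$

As usual, $v,p$ are even in $z$ and $w,\theta$ are odd. This describes the layer $0<z<\pi$ with $w=\theta=0$ and $\partial_zv=0$ on both lids.

Let $H$ be the space of $U=(v,\theta)\in L^2$ with these parities such that $v$ has zero mean and $\operatorname{div}\int_{\mathbb T}v\,dz=0$. Its norm is $\|\cdot\|$. The phase space is $V=H\cap H^1$.

The process $\beta$ is a standard Brownian motion in $\mathbb R^d$, and $G:\mathbb R^d\to H$ is a linear map whose values are trigonometric polynomials. We assume:

**(N)** The range of $G$ contains the eleven fields

$$
(l^\perp\cos(l\cdot x),0),\quad (l^\perp\sin(l\cdot x),0)\qquad\text{for } l=(1,0),\,(0,1),\,(1,1),
$$

$$
(e_1\cos z,0),\quad (e_2\cos z,0),\quad (0,\sin z),\quad (0,\cos x_1\sin z),\quad (0,\sin x_1\sin z).
$$

Let $P_t(U_0,\cdot)$ be the law of the solution at time $t$.

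**Main Theorem.** *Let $\nu,\kappa>0$ and $f_0\in\mathbb R$, let $F\in H$ be real analytic, and assume (N). Then (1.1) has a unique invariant probability measure $\mu_*$ on $V$. It has full support, and there are $C,\lambda>0$ such that*

$$
\|P_t(U_0,\cdot)-\mu_*\|_{TV}\le C\,(1+\|U_0\|^2)\,e^{-\lambda t}\qquad\text{for all }U_0\in V,\ t\ge0 .
$$

There is no restriction on the size of $F$ or $G$, and $d=11$ is allowed for every viscosity. We do not claim that eleven is minimal. Lateral walls, and noise acting on the temperature alone, are not covered.

### 1.3. Obstructions and ingredients

**1.3.0. Probabilistic framework.** We apply Harris' theorem (Theorem 5.1). It requires:

1. a Lyapunov function;
2. an overlap between the transition probabilities issued from points near one reference state;
3. a uniform chance of reaching the vicinity of that state.

The energy provides the first item.

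**1.3.1. Two obstructions to mixing.**

*No moments for the Jacobian.* The known $H^1$ bounds are exponential in the energy, which is why the moments in [GKVZ] are logarithmic. The bound on the linearized flow $J$ is in turn exponential in $\int\|U\|_{H^1}^2\|U\|_{H^2}^2\,dt$. It does not even give $\mathbb E\log\|J\|<\infty$. A fixed contraction per unit time, as in [HM1, LXZ1], therefore cannot be shown to compensate for large excursions. The recent methods of [LLS, PR] need fewer moments, but they still require control of the separation during such excursions.

*Finite rank.* One can try to make two solutions meet exactly while both are small. This is done in [Od, DZZ], where every mode is forced. With $d$ scalar controls, frequency $N$ is reached only after about $N$ Lie brackets. The estimates of [MP, HM2] lose a power at each bracket, which leads to a cost doubly exponential in $N$. Viscosity gains only $e^{-cN^2t}$.

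**1.3.2. Ingredients from control theory.**

*Stabilization for the linearized system.* We show that frequencies up to $N$ can be observed at cost $e^{N^{4/3}}$, with overwhelming probability. This is the new step. On a very short interval, the observation is a holomorphic function of the Brownian scaling parameter and of a fixed number of Gaussian variables. All the brackets we need occur among its Taylor coefficients, so a single propagation-of-smallness estimate replaces the $N$ successive losses. Short-time expansions of this kind go back to Kusuoka and Stroock [KS], and analyticity is used for mixing in [KNS].

The result is a weak observability inequality on an interval of length $N^{-1/4}$, with remainder $e^{-2N^{3/2}}$. We apply the regularized control of [LXZ1] on a sequence of such intervals, as in the Lebeau–Robbiano method [LR]. The perturbation then vanishes in finite time.

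*Global controllability.* The force $F$ may create several attractors. We connect them by the Agrachev–Sarychev method [AS], in the scaling form of [GHM, BGN].

### 1.4. Organization and notation

Section 2 describes the setting. Section 3 proves the stabilization theorem and the overlap estimate. Section 4 treats controllability and irreducibility, and Section 5 proves the Main Theorem. Standard estimates are in the Appendix.

With $\Lambda=(-\Delta)^{1/2}$, we put $\|U\|_{s,\sigma}=\|\Lambda^se^{\sigma\Lambda}U\|$ and $\|U\|_s=\|U\|_{s,0}$. The projection $\mathsf P_N$ keeps the frequencies of length at most $N$, and $H_N=\mathsf P_NH$. The columns of $G$ are $g_1,\dots,g_d$. The filtration of $\beta$ is $(\mathcal F_t)$. Total variation distances take values in $[0,1]$. Constants $c,C$ may depend on the coefficients of (1.1), but never on $N$.

## 2. Probabilistic setup and Malliavin calculus

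### 2.1. Well-posedness and Markovian framework

Let $\Pi$ be the orthogonal projection onto $H$, and let $w(v)=-\int_0^z\operatorname{div}v\,dz'$. Define

$$
A_0U=(-\nu\Delta v,-\kappa\Delta\theta),\qquad A_1U=\Pi\Big(f_0v^\perp-\nabla\!\int_0^z\theta\,dz',\,0\Big),\qquad A=A_0+A_1,
$$

$$
B(U,U')=\Pi\big(v\cdot\nabla U'+w(v)\partial_zU'\big),\qquad \mathfrak B(U)\xi=B(U,\xi)+B(\xi,U).
$$

The operator $A$ commutes with $\mathsf P_N$. For a continuous path $\omega$ in $\mathbb R^d$ with $\omega(0)=0$, consider

$$
dU+(AU+B(U,U))\,dt=F\,dt+G\,d\omega,\qquad U(0)=U_0. \tag{2.1}
$$

System (1.1) is the case $\omega=\beta$. Uniformly in $\sigma\ge0$ we have (Appendix A)

$$
\begin{gathered}
\|A_1U\|_{0,\sigma}\le C\|U\|_{1,\sigma},\qquad \|B(U,U')\|_{0,\sigma}\le C\|U\|_{3/2,\sigma}\|U'\|_{3/2,\sigma},\\
\|\mathfrak B(U)\xi\|_{0,\sigma}\le C\|U\|_{3,\sigma}\|\xi\|_{1,\sigma}.
\end{gathered}\tag{2.2}
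$$

For $M$ large, the scalar product $(U,U')_*=\langle v,v'\rangle+M\langle\theta,\theta'\rangle$ satisfies

$$
(AU,U)_*\ge c\|U\|_1^2,\qquad (B(U',U),U)_*=0. \tag{2.3}
$$

The following form of global well-posedness is known; see Appendix A.

**Proposition 2.1.** *For $U_0\in V$ and $T>0$, equation (2.1) has a unique solution $U(t)=S_t(U_0,\omega)$ in $C([0,T];V)\cap L^2(0,T;H^2)$. The map $(U_0,\omega)\mapsto U$ from $V\times C([0,T])$ to this space is continuous and bounded on bounded sets.*

Thus (1.1) defines a Markov process in $V$. Itô's formula and (2.3) give

$$
\mathbb E\|U(t)\|^2\le Ce^{-ct}\|U_0\|^2+C. \tag{2.4}
$$

### 2.2. Analytic solutions and their derivatives

Let $\nu_0=\min(\nu,\kappa)$, and fix $\sigma_0>0$ with $\|F\|_{0,\sigma_0}<\infty$. The next lemma is a version of the Foias–Temam estimate [FT]. It is proved in Appendix A.

**Lemma 2.2.** *There are $\eta,T_0\in(0,1)$ and $C_0>0$, with $\nu_0T_0\le\sigma_0$, such that the following holds for $0\le\sigma\le\sigma_0/2$ and $T\le T_0$. For complex data with $\|U_0\|_{1,\sigma}<2\eta$ and $\|\omega\|_\infty<2\eta$, equation (2.1) has a solution on $[0,T]$ satisfying*

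$$
\sup_{t\le T}\|U(t)\|_{1,\sigma+\nu_0t/2}\le C_0\big(\|U_0\|_{1,\sigma}+\|\omega\|_\infty+\sqrt T\big)\le1 .
$$

*In this norm, the solution depends holomorphically on $(U_0,\omega)$.*

Fix $T_1\le T_0$ with $C_0\sqrt{T_1}<\eta/2$, and set

$$
\sigma_*=\nu_0T_1/2,\qquad U_*=S_{T_1}(0,0),\qquad \mathcal O=\{U\in V:\|U\|_{1,\sigma_*}<\eta\},\qquad \Omega_t=\Big\{\sup_{s\le t}|\beta(s)|<\eta\Big\}.
$$

Then $\|U_*\|_{1,\sigma_*}<\eta/2$. If $U_0\in\mathcal O$ and $t\le T_0$, then on $\Omega_t$ we have $\|U(s)\|_{1,\sigma_*}\le1$, and hence $\|U(s)\|_{3,\sigma_*/2}\le C$, for all $s\le t$.

Let $J_{s,t}$ be the propagator of the linearized equation

$$
\partial_t\xi+A\xi+\mathfrak B(U)\xi=0.
$$

Energy estimates based on (2.2) give, on $\Omega_t$,

$$
\|J_{s,t}\|_{\mathcal L(H)}\le e^{C(t-s)},\qquad \|J_{s,t}g\|_{0,\sigma_*/2}\le C\quad\text{for }g\in\{g_1,\dots,g_d\}. \tag{2.5}
$$

The linearized equation depends affinely on $U\in C([0,t];H^3)$. So $J_{s,t}\in\mathcal L(H)$ is a bounded holomorphic function of $\omega$ on $\{\|\omega\|_\infty<2\eta\}$. By Cauchy's estimate,

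$$
\|D_\omega J_{s,t}[\omega']\|_{\mathcal L(H)}\le C\|\omega'\|_\infty\quad\text{on }\Omega_t. \tag{2.6}
$$

The derivative of $U(t)$ with respect to $U_0$ is $J_{0,t}$. Its derivative in a Cameron–Martin direction $h$ is $\int_0^tJ_{s,t}G\dot h(s)\,ds$.

We only need finitely many such directions on each interval $I=[t_0,t_1]$. Divide $I$ into $n$ equal intervals $I_1,\dots,I_n$. Let $\zeta_i\in\mathbb R^d$ be the increment of $\beta$ over $I_i$, divided by $|I_i|^{1/2}$. Then

$$
\beta(t)=\beta^\circ(t)+\sum_{i=1}^n\zeta_i\,|I_i|^{-1/2}\,|I_i\cap[0,t]|,
$$

where $\zeta=(\zeta_i)$ is a standard Gaussian vector in $\mathbb R^{dn}$, independent of $\beta^\circ$. We write $\partial_\zeta$ for differentiation with $\beta^\circ$ fixed. A unit change of $\zeta$ moves the path by at most $|I|^{1/2}$ in the uniform norm. The operator $\mathcal A=\partial_\zeta U(t_1):\mathbb R^{dn}\to H$ is

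$$
\mathcal Ah=\sum_{i=1}^n|I_i|^{-1/2}\int_{I_i}J_{t,t_1}Gh_i\,dt. \tag{2.7}
$$

Thus $\mathcal A\mathcal A^*$ is both a truncated Malliavin matrix and the Gramian for piecewise constant controls.

## 3. Stabilization analysis and overlap of transition probabilities

Given a large integer $j$, set

$$
N=j^8,\qquad \tau=j^{-2}=N^{-1/4},\qquad n=\lceil e^{4N^{3/2}}\rceil,\qquad \alpha=4e^{-10N^{3/2}}.
$$

Let $I=[t_0,t_1]\subset[0,T_0]$ have length $\tau$, and let $J=J_{t_0,t_1}$. On $\Omega_{t_1}$ we define the regularized control operator, as in [LXZ1], and its residual:

$$
\mathcal C=\mathcal A^*(\mathcal A\mathcal A^*+\alpha)^{-1}J,\qquad \mathcal R=J-\mathcal A\mathcal C .
$$

**Theorem 3.1** (Stabilization along trajectories). *There are $j_0$ and $C$ such that, for all $j\ge j_0$, $U_0\in\mathcal O$ and $I$ as above,*

$$
\mathbb E\big(\mathbf 1_{\Omega_{t_1}}\|\mathcal R\|\,\big|\,\mathcal F_{t_0}\big)\le e^{-N^{3/2}}, \tag{3.1}
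$$

$$
\|\mathcal C\|+\|\partial_\zeta\mathcal C\|\le e^{CN^{3/2}}\quad\text{on }\Omega_{t_1}. \tag{3.2}
$$

**Proposition 3.2** (Overlap). *There are $T,p_*,C_*>0$ such that*

$$
\|P_T(U_0,\cdot)-P_T(U_0',\cdot)\|_{TV}\le1-p_*+C_*\|U_0-U_0'\|\qquad\text{for all }U_0,U_0'\in\mathcal O .
$$

### 3.1. Stabilization for the linearized equation

The proof of Theorem 3.1 has four steps.

- *Step 1.* Every mode in $H_N$ is generated by brackets of length $O(N)$, arranged in five blocks.
- *Step 2.* In a Galerkin system, a fixed adjoint state is detected with probability bounded below.
- *Step 3.* Repetition and a net argument give weak observability for the full equation.
- *Step 4.* Duality gives the bounds on $\mathcal C$ and $\mathcal R$.

#### 3.1.1. Step 1: Generation of the Fourier modes

We complexify $H$ and extend $B$ and $\langle\cdot,\cdot\rangle$ bilinearly. Let $\mathcal G$ consist of the fields

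$$
X_l=(l^\perp e^{\mathrm il\cdot x},0)\ \ (l=\pm e_1,\pm e_2),\qquad Z_c=(c\cos z,0)\ \ (c=e_1,e_2),\qquad \Theta=(0,e^{-\mathrm ix_1}\sin z).
$$

By (N), they lie in $G(\mathbb C^d)$. Each $\Gamma\in\mathcal G$ satisfies $B(\Gamma,\Gamma)=0$, and so do its real and imaginary parts.

A *word* is a field of the form

$$
\mathfrak B(\Gamma_1)^{n_1}\cdots\mathfrak B(\Gamma_5)^{n_5}g,\qquad \Gamma_i\in\mathcal G,\quad n_i\ge0,\quad g\in\{g_1,\dots,g_d\}.
$$

Its *length* is $n_1+\dots+n_5$, and each power is called a *block*.

**Lemma 3.3.** *Every unit vector of $H_N$ is a linear combination of words of length at most $CN$, with coefficients of $\ell^1$ norm at most $C^N$.*

*Proof.* Since $\dim H_N\le CN^3$, it suffices to treat single modes. These are the fields $(k^\perp e^{\mathrm ik\cdot x},0)$ with $k\ne0$, and the elements of

$$
E_{k,m}=\{(a\,e^{\mathrm ik\cdot x}\cos mz,\ b\,e^{\mathrm ik\cdot x}\sin mz):a\in\mathbb C^2,\ b\in\mathbb C\},\qquad k\in\mathbb Z^2,\ m\ge1 .
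$$

We use two identities. First, let $k\neq0$ and $Y=(k^\perp r_1(z),r_2(z))e^{\mathrm ik\cdot x}$. Its vertical velocity vanishes, so

$$
\mathfrak B(Z_c)Y=\mathrm i(c\cdot k)\cos z\;Y. \tag{3.3}
$$

Second, $\mathfrak B(X_l)$ maps $E_{k,m}$ to $E_{k+l,m}$ by

$$
(a,b)\mapsto\mathrm i\big(sa+(a\cdot l)l^\perp,\ sb\big),\qquad s=l^\perp\cdot k\in\mathbb Z. \tag{3.4}
$$

The map $a\mapsto(a\cdot l)l^\perp$ has norm one and square zero. Hence, if $s\ne0$, the map (3.4) is invertible and its inverse has norm at most $2$.

(a) Apply powers of $\mathfrak B(Z_{e_1})$ to the forced fields $(k^\perp e^{\mathrm ik\cdot x},0)$, $k=(1,0),(1,1)$, and $(0,e^{\mathrm ix_1}\sin z)$. The functions $\cos mz$ and $\sin mz/\sin z$ are Chebyshev polynomials in $\cos z$, with coefficients of $\ell^1$ norm at most $3^m$. So one block gives

$$
(k^\perp e^{\mathrm ik\cdot x}\cos mz,0)\ \text{ for }k=(1,0),(1,1),\qquad\text{and}\qquad (0,e^{\mathrm ix_1}\sin mz).
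$$

(b) Apply (3.4) with $k=(1,0)$ and $l=e_2$. It sends $a=e_2$ to $-\mathrm i(1,1)$ and $b=1$ to $-\mathrm i$. Together with the direction $(1,1)^\perp$ from (a), this gives all of $E_{(1,1),m}$ with two blocks.

(c) Any $k\ne0$ is reached from $(1,1)$ by two straight runs along which $s\neq0$. If $k_1\neq0$, pass through $(k_1,1)$. If $k_1=0$, pass through $(1,k_2)$. There are at most $|k_1|+|k_2|+3$ steps, and each multiplies the coefficients by at most $2$. This gives $E_{k,m}$ with four blocks.

(d) A fifth block gives the remaining modes. For $l=e_1,e_2$, formula (3.4) yields

$$
\mathfrak B(X_l)(l\,e^{-\mathrm il\cdot x}\cos mz,0)=(\mathrm i\,l^\perp\cos mz,0).
$$

A direct computation gives

$$
\mathfrak B(\Theta)(e_1e^{\mathrm ix_1}\cos mz,0)=-\frac{\mathrm i}{2m}\big(0,\ (m+1)\sin(m+1)z-(m-1)\sin(m-1)z\big).
$$

Since $(0,\sin z)$ is forced, telescoping produces every $(0,\sin mz)$, with coefficients growing polynomially in $m$. This gives $E_{0,m}$.

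Finally, for $k\ne0$ choose $c$ with $c\cdot k\ne0$. By (3.3),

$$
\mathfrak B(Z_c)(k^\perp e^{\mathrm ik\cdot x}\cos z,0)=\tfrac{\mathrm i}2(c\cdot k)\big(k^\perp e^{\mathrm ik\cdot x}(1+\cos2z),0\big).
$$

Subtracting an element of $E_{k,2}$ leaves the $z$-independent mode. ∎

#### 3.1.2. Step 2: Detection of a fixed adjoint state

Put $L=N^2$, $\delta=L^{-8}$ and $R_1=2+2\|G\|$. On $H_L$, let $\mathfrak B_L(u)=\mathsf P_L\mathfrak B(u)$ and $\mathcal N(u)=\mathsf P_LF-Au-\mathsf P_LB(u,u)$. Consider the Galerkin system and its adjoint equation, both solved forward in time:

$$
du=\mathcal N(u)\,dt+G\,d\beta,\qquad \dot\psi=(A+\mathfrak B_L(u))^{\mathsf T}\psi. \tag{3.5}
$$

Here $\mathsf T$ denotes transposition for $\langle\cdot,\cdot\rangle$. By (2.3) the solution is global, and $(u,\psi)$ is a Markov process. By (2.2), on bounded sets of $u$ the vector field $\mathcal N$ and the operator $A+\mathfrak B_L(u)$ are bounded by $CL^3$.

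**Lemma 3.4.** *There is $p_0>0$ such that the following holds for all large $N$. If the real initial data satisfy $\|u(0)\|\le R_1$, $\|\psi(0)\|\le3$ and $\|\mathsf P_N\psi(0)\|\ge1/20$, then*

$$
\mathbb P\Big(\sup_{0\le t\le\delta}|G^{\mathsf T}\psi(t)|>e^{-N^{5/4}}\Big)\ge p_0 .
$$

*Proof.* Write $\psi_0=\psi(0)$, $\varepsilon=e^{-N^{5/4}}$ and $\rho_0=\delta^{1/2}=L^{-4}$.

*Part 1: Rescaling.* For $\rho\in\mathbb C$ and $\omega\in C([0,1];\mathbb C^d)$, solve on $[0,1]$

$$
y'=\rho^2\mathcal N(y+\rho G\omega),\qquad \Psi'=\rho^2\big(A+\mathfrak B_L(y+\rho G\omega)\big)^{\mathsf T}\Psi,\qquad (y,\Psi)(0)=(u(0),\psi_0). \tag{3.6}
$$

Set $\Phi(\rho,\omega)=G^{\mathsf T}\Psi(1)$. Since $\rho_0^2L^3\to0$, the following is true for any fixed $K$ and all large $N$: the function $\Phi$ is holomorphic on $\{|\rho|<K\rho_0,\ \|\omega\|_\infty<K\}$ and bounded there by $4\|G\|$. By Brownian scaling, for real $\rho>0$ the vector $\Phi(\rho,\beta)$ has the law of $G^{\mathsf T}\psi(\rho^2)$. It therefore suffices to prove

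$$
\int_0^1\mathbb P\big(|\Phi(\rho_0r,\beta)|>\varepsilon\big)\,dr\ge p_0. \tag{3.7}
$$

Let $h_1,\dots,h_5$ be congruent nonnegative tent functions, with $h_i$ supported in $[\frac{i-1}5,\frac i5]$ and $\int|h_i'|^2=1$. Put $\bar h=\int h_i>0$. Decompose

$$
\beta=\beta^\circ+\sum_{i=1}^5q_ih_i,
$$

where $q=(q_i)$ is a standard Gaussian vector in $\mathbb R^{5d}$, independent of $\beta^\circ$. Choose $K_0$ with $\mathbb P(\|\beta^\circ\|_\infty\le K_0)\ge1/2$. From now on, fix a path $\beta^\circ$ with this bound.

*Part 2: The words are Taylor coefficients.* Let $\Gamma_i=G\gamma_i\in\mathcal G$ for $1\le i\le5$, and take $q_i=b_i\gamma_i$ with $b\in\mathbb C^5$. Put

$$
\hat b=\rho^3b,\qquad Z=\sum_i\hat b_ih_i\Gamma_i,\qquad \tilde y=y+\rho G\beta^\circ .
$$

For $\omega=\beta^\circ+\sum q_ih_i$ we have $y+\rho G\omega=\tilde y+\rho^{-2}Z$. Moreover $B(Z,Z)=0$, because $h_ih_{i'}=0$ for $i\neq i'$ and $B(\Gamma_i,\Gamma_i)=0$. Hence (3.6) becomes

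$$
y'=\rho^2\mathcal N(\tilde y)-AZ-\mathfrak B_L(Z)\tilde y,\qquad \Psi'=\rho^2\big(A+\mathfrak B_L(\tilde y)\big)^{\mathsf T}\Psi+\mathfrak B_L(Z)^{\mathsf T}\Psi .
$$

This system is polynomial in $(\rho,\hat b)$. So $\Phi=\Phi^\sharp(\rho,\rho^3b)$ for a function $\Phi^\sharp$ holomorphic near the origin. At $\rho=0$ the second equation is explicit:

$$
\Phi^\sharp(0,\hat b)=G^{\mathsf T}e^{\bar h\hat b_5\mathfrak B_L(\Gamma_5)^{\mathsf T}}\cdots e^{\bar h\hat b_1\mathfrak B_L(\Gamma_1)^{\mathsf T}}\psi_0 .
$$

For a multi-index $\mathbf n=(n_1,\dots,n_5)$, the coefficient of $\rho^{3|\mathbf n|}b^{\mathbf n}$ in $\Phi$ equals the coefficient of $\hat b^{\mathbf n}$ in $\Phi^\sharp(0,\hat b)$. Its components are

$$
\frac{\bar h^{|\mathbf n|}}{\mathbf n!}\,\big\langle\psi_0,\ \mathfrak B(\Gamma_1)^{n_1}\cdots\mathfrak B(\Gamma_5)^{n_5}g\big\rangle,\qquad g\in\{g_1,\dots,g_d\}, \tag{3.8}
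$$

provided $|\mathbf n|\le CN$. We could drop $\mathsf P_L$ here, because all the frequencies involved are $O(N)$ and $L=N^2$.

*Part 3: Conclusion.* Let $E$ be the set of $(r,q)\in[0,1]\times[-1,1]^{5d}$ at which $|\Phi(\rho_0r,\beta^\circ+\sum q_ih_i)|\le\varepsilon$. Suppose that $E$ has Lebesgue measure at least $1$.

We apply Lemma B.1 in the $1+5d$ variables $(r,q)$, whose number does not depend on $N$. It gives $|\Phi|\le C\varepsilon^\vartheta$ on the complex unit polydisc, for a fixed $\vartheta>0$. By Cauchy's estimate and (3.8), every word $W$ of length $|\mathbf n|\le CN$ satisfies

$$
|\langle\psi_0,W\rangle|\le C\varepsilon^\vartheta\,\mathbf n!\,(C\rho_0^{-3})^{|\mathbf n|}\le\varepsilon^\vartheta e^{CN\log N}.
$$

Lemma 3.3 then gives $\|\mathsf P_N\psi_0\|\le\exp(CN\log N-\vartheta N^{5/4})$. This is impossible for large $N$.

So the complement of $E$ in the box has measure at least $1$. The density of $q$ on $[-1,1]^{5d}$ is at least $(2\pi e)^{-5d/2}$. Hence (3.7) holds with $p_0=\frac12(2\pi e)^{-5d/2}$. ∎

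#### 3.1.3. Step 3: Quantitative weak observability inequality

**Proposition 3.5.** *Let $j$ be large and $U_0\in\mathcal O$. There is an event $\mathcal B$ with $\mathbb P(\mathcal B\,|\,\mathcal F_{t_0})\le e^{-N^6}$ such that, on $\Omega_{t_1}\setminus\mathcal B$, for all $\varphi\in H$,*

$$
\|J^*\varphi\|\le e^{2N^{4/3}}\sup_{t\in I}|G^*J_{t,t_1}^*\varphi|+e^{-2N^{3/2}}\|\varphi\|. \tag{3.9}
$$

*Proof.* Put $\ell=L^{-4}$ and $\varepsilon_N=e^{-N^{4/3}}$. Divide $I$ into $j^{62}$ windows $[s,s+\ell]$. Call a window *blind* if there is a unit vector $\varphi\in H$ with

$$
\|\mathsf P_N\varphi\|\ge\tfrac18,\qquad \sup_{s\le t\le s+\ell}|G^*J_{t,s+\ell}^*\varphi|\le\varepsilon_N .
$$

*Part 1: Galerkin approximation on a window.* We work on $\Omega_{s+\ell}$. Let $u$ solve (3.5) with $u(s)=\mathsf P_LU(s)$, and let $J^L$ be its linearized flow on $H_L$. Since $\ell L^3=1/L$, for large $N$ we have on the window

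$$
\|u\|\le R_1,\qquad \|J^L_{t,t'}-\mathrm{Id}\|\le C/L. \tag{3.10}
$$

The bound $\|U\|_{1,\sigma_*}\le1$ gives $\|(1-\mathsf P_L)U\|_{3/2}\le Ce^{-cL}$. By (2.2), $\mathsf P_LU$ therefore solves the Galerkin equation up to an error $Ce^{-cL}$. Gronwall's lemma, with Lipschitz constant $CL^3$ and time $\ell$, gives $\|U-u\|_{3/2}\le Ce^{-cL}$, after decreasing $c$.

Next let $\xi(t')=J_{t,t'}g$, where $g$ is a column of $G$. By (2.5), $\|(1-\mathsf P_L)\xi\|_{3/2}\le Ce^{-cL}$. So $\mathsf P_L\xi$ solves the linearized Galerkin equation up to an error $Ce^{-cL}$. Gronwall's lemma again gives

$$
\|J_{t,s+\ell}\,g-J^L_{t,s+\ell}\,g\|\le Ce^{-cN^2},\qquad s\le t\le s+\ell. \tag{3.11}
$$

*Part 2: Blind windows are rare.* Suppose that the window is blind, with witness $\varphi$. Then $\psi(t)=(J^L_{t,s+\ell})^*\mathsf P_L\varphi$ solves the second equation in (3.5). By (3.11), $|G^{\mathsf T}\psi|\le2\varepsilon_N$ on the window. By (3.10), $\psi(s)$ belongs to

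$$
\Sigma=\{\psi\in H_L:\|\psi\|\le2,\ \|\mathsf P_N\psi\|\ge1/10\}.
$$

Fix a deterministic $\varepsilon_N$-net in $\Sigma$. Since $\dim H_L\le CN^6$, we can take it with at most $\exp(CN^{22/3})$ points. Replace $\psi(s)$ by a point of the net within distance $\varepsilon_N$. By (3.10), the new solution satisfies, throughout the window,

$$
\|u\|\le R_1,\qquad\|\psi\|\le3,\qquad\|\mathsf P_N\psi\|\ge\tfrac1{20},\qquad|G^{\mathsf T}\psi|\le C\varepsilon_N\le e^{-N^{5/4}}. \tag{3.12}
$$

For each fixed point of the net, the process $(u,\psi)$ is adapted. Cut the window into $N^8$ intervals of length $\delta$, and apply Lemma 3.4 successively at their left endpoints. Given $\mathcal F_s$, the probability of (3.12) is at most $(1-p_0)^{N^8}$.

Let $\mathcal B$ be the event that (3.12) holds for some window and some point of the net. Then

$$
\mathbb P(\mathcal B\,|\,\mathcal F_{t_0})\le j^{62}\exp(CN^{22/3}-p_0N^8)\le e^{-N^6},
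$$

and no window is blind on $\Omega_{t_1}\setminus\mathcal B$.

*Part 3: A frequency dichotomy.* Work on $\Omega_{t_1}\setminus\mathcal B$, and put $\varphi(t)=J_{t,t_1}^*\varphi$. The adjoint equation $\dot\varphi=(A+\mathfrak B(U))^*\varphi$ and (2.2) give

$$
-\frac d{dt}\|\varphi(t)\|^2\le-\nu_0\|\varphi(t)\|_1^2+C\|\varphi(t)\|^2,\qquad \Big\|\frac d{dt}\mathsf P_N\varphi(t)\Big\|\le CN^2\|\varphi(t)\|. \tag{3.13}
$$

Suppose first that $\|\mathsf P_N\varphi(t)\|\le\frac12\|\varphi(t)\|$ throughout the second half of $I$. Then $\|\varphi(t)\|_1^2\ge\frac34N^2\|\varphi(t)\|^2$ there. Hence

$$
\|\varphi(t_0)\|\le Ce^{-cN^2\tau}\|\varphi\|=Ce^{-cN^{7/4}}\|\varphi\|,
$$

which implies (3.9).

Otherwise, $\|\mathsf P_N\varphi(t')\|>\frac12\|\varphi(t')\|$ for some $t'$ in the second half. Let $[s,s+\ell]$ be the last window with $s+\ell\le t'$. By (3.13) and $\ell N^2\to0$,

$$
\|\mathsf P_N\varphi(s+\ell)\|\ge\tfrac14\|\varphi(t')\|\ge\tfrac18\|\varphi(s+\ell)\|.
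$$

This window is not blind, so $\|\varphi(s+\ell)\|\le\varepsilon_N^{-1}\sup_I|G^*\varphi(t)|$. Since $\|\varphi(t_0)\|\le C\|\varphi(s+\ell)\|$, we obtain (3.9) again. ∎

#### 3.1.4. Step 4: Regularized stabilization

*Proof of Theorem 3.1.* The columns of $G$ are smooth, so $t\mapsto G^*J^*_{t,t_1}\varphi$ is Lipschitz with constant $C\|\varphi\|$. By (2.7), its average over $I_i$ is $|I_i|^{-1/2}(\mathcal A^*\varphi)_i$. Therefore

$$
\sup_I|G^*J^*_{t,t_1}\varphi|\le(n/\tau)^{1/2}|\mathcal A^*\varphi|+Cn^{-1}\|\varphi\| .
$$

Insert this in (3.9). On $\Omega_{t_1}\setminus\mathcal B$, for large $j$,

$$
\|J^*\varphi\|\le K|\mathcal A^*\varphi|+\varepsilon\|\varphi\|,\qquad K=e^{3N^{3/2}},\quad\varepsilon=2e^{-2N^{3/2}} .
$$

Since $\alpha=(\varepsilon/K)^2$, this gives $\|J^*\varphi\|^2\le2K^2\langle(\mathcal A\mathcal A^*+\alpha)\varphi,\varphi\rangle$. By duality,

$$
\|(\mathcal A\mathcal A^*+\alpha)^{-1/2}J\|\le\sqrt2K .
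$$

Now $\mathcal R=\alpha(\mathcal A\mathcal A^*+\alpha)^{-1}J$. Hence $\|\mathcal R\|\le\sqrt{2\alpha}\,K=\sqrt2\,\varepsilon$ on $\Omega_{t_1}\setminus\mathcal B$, while $\|\mathcal R\|\le\|J\|\le C$ on all of $\Omega_{t_1}$. This proves (3.1).

By (2.5)–(2.7), the operators $J$, $\mathcal A$, $\partial_\zeta J$ and $\partial_\zeta\mathcal A$ are bounded by $C$ on $\Omega_{t_1}$. Differentiating the formula for $\mathcal C$ gives $\|\mathcal C\|+\|\partial_\zeta\mathcal C\|\le C\alpha^{-2}$. This is (3.2). ∎

### 3.2. Overlap of transition probabilities

*Proof of Proposition 3.2.* Increase $j_0$ so that $T=\sum_{j\ge j_0}j^{-2}\le T_0$. Put $s_{j_0}=0$ and $s_{j+1}=s_j+j^{-2}$. Let $\zeta^{(j)}\in\mathbb R^{dn_j}$, $\mathcal A_j$, $\mathcal C_j$ and $\mathcal R_j$ be the objects attached to $[s_j,s_{j+1}]$. On this interval, $N^{3/2}=j^{12}$.

Let $\chi$ be a Lipschitz function of $\sup_{[0,T]}|\beta|$ with values in $[0,1]$. We take it equal to $1$ when this supremum is at most $\eta/4$, and to $0$ when it is at least $\eta/2$. Then $p_*=\mathbb E\chi>0$.

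Let $f$ be a $C^1$ function of finitely many Fourier coefficients, with $0\le f\le1$ and bounded gradient. Define

$$
Qf(U_0)=\mathbb E\big[\chi\,f(S_T(U_0,\beta))\big],\qquad U_0\in\mathcal O .
$$

Fix $\xi$ with $\|\xi\|_{1,\sigma_*}<\infty$. By Lemma 2.2 we may differentiate under the expectation:

$$
DQf(U_0)\xi=\mathbb E\big[\chi\,\langle\nabla f(U(T)),J_{0,T}\xi\rangle\big].
$$

Set $\xi_{j_0}=\xi$. On $\Omega_{s_{j+1}}$, define $\xi_{j+1}=\mathcal R_j\xi_j$ and $h^{(j)}=\mathcal C_j\xi_j$. The vector $\xi_j$ is $\mathcal F_{s_j}$-measurable, so (3.1) gives

$$
\mathbb E\big[\mathbf 1_{\Omega_{s_j}}\|\xi_j\|\big]\le\pi_j\|\xi\|,\qquad \pi_j=\exp\Big(-\sum_{i=j_0}^{j-1}i^{12}\Big). \tag{3.14}
$$

Since $J_{s_j,s_{j+1}}\xi_j=\mathcal A_jh^{(j)}+\xi_{j+1}$, we have on $\Omega_T$, for every $m>j_0$,

$$
J_{0,T}\xi=\sum_{j=j_0}^{m-1}J_{s_{j+1},T}\mathcal A_jh^{(j)}+J_{s_m,T}\xi_m. \tag{3.15}
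$$

The $j$-th term of the sum is the derivative of $U(T)$ with respect to $\zeta^{(j)}$ in the direction $h^{(j)}$.

Condition on everything but $\zeta^{(j)}$. The field $\chi h^{(j)}$ is then a Lipschitz function of $\zeta^{(j)}$. Its support is compact and lies in the open set $\Omega_T$, where $f(U(T))$ is $C^1$. Finite-dimensional Gaussian integration by parts gives

$$
\mathbb E\big[\chi\,\partial_{\zeta^{(j)}}f(U(T))\cdot h^{(j)}\big]=\mathbb E\Big[f(U(T))\Big(\chi\,h^{(j)}\cdot\zeta^{(j)}-\operatorname{div}_{\zeta^{(j)}}(\chi h^{(j)})\Big)\Big].
$$

The vector $\xi_j$ does not depend on $\zeta^{(j)}$. The dimension $dn_j$ is at most $e^{Cj^{12}}$, and so is $|\zeta^{(j)}|$ on $\Omega_T$. By (3.2) and (3.14), the right-hand side is bounded in absolute value by $e^{Cj^{12}}\pi_j\|\xi\|$.

The last term in (3.15) contributes at most $C\|\nabla f\|_\infty\pi_m\|\xi\|$, which tends to zero as $m\to\infty$. Hence

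$$
|DQf(U_0)\xi|\le C_*\|\xi\|,\qquad C_*=\sum_{j\ge j_0}e^{Cj^{12}}\pi_j .
$$

The series converges, because $-\log\pi_j\sim j^{13}/13$. The constant $C_*$ does not depend on $f$.

The set $\mathcal O$ is convex, and $0\le P_Tf-Qf\le1-p_*$. Therefore

$$
P_Tf(U_0)-P_Tf(U_0')\le1-p_*+C_*\|U_0-U_0'\| .
$$

Such functions $f$ suffice to compute the total variation distance between Borel probability measures on $V$. ∎

## 4. Global controllability and irreducibility

**Theorem 4.1** (Global approximate controllability). *For all $U_0,U_1\in V$ and $\varepsilon,s>0$, there are $t\in(0,s]$ and a path $\omega$ such that $\|S_t(U_0,\omega)-U_1\|_1<\varepsilon$.*

**Proposition 4.2** (Irreducibility). *For every $r>0$ there is $T_2>0$ such that, for every $R>0$,*

$$
\inf_{U_0\in V,\ \|U_0\|\le R}\mathbb P\big(\|S_{T_2}(U_0,\beta)-U_*\|_{1,\sigma_*}<r\big)>0 .
$$

A controllability theorem of this kind is proved in [BGN] for a different set of forced modes. We give the argument for ours.

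### 4.1. Global controllability

*Step 1: A scaling limit.* Let $U_0\in V\cap H^2$ and $\gamma\in\mathbb R^d$, and let $Y\in H$ be a trigonometric polynomial. Put $\omega_\delta(t)=\gamma t/\delta$. We claim that

$$
S_\delta(U_0+\delta^{-1/2}Y,\omega_\delta)-\delta^{-1/2}Y\longrightarrow U_0+G\gamma-B(Y,Y)\quad\text{in }V\text{ as }\delta\to0. \tag{4.1}
$$

For $0\le t\le\delta$, set $X(t)=U_0+(t/\delta)(G\gamma-B(Y,Y))$, and write the solution as $\delta^{-1/2}Y+X+e$. Then $e(0)=0$ and

$$
\dot e+Ae+\delta^{-1/2}\mathfrak B(Y)e+\mathfrak B(X)e+B(e,e)=-\delta^{-1/2}\big(AY+\mathfrak B(Y)X\big)+\big(F-AX-B(X,X)\big).
$$

On the right, the first bracket is bounded in $H^1$ and the second in $L^2$, uniformly in $\delta$. Test with $\Lambda^2e$ and use (2.2), which gives in particular $\|B(e,e)\|\le C\|e\|_1\|e\|_2$. As long as $\|e\|_1$ stays below a fixed small constant, we obtain

$$
\frac d{dt}\|e\|_1^2\le C\delta^{-1}\|e\|_1^2+C .
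$$

For small $\delta$, this yields $\|e\|_1^2\le C\delta$ on $[0,\delta]$, and (4.1) follows.

*Step 2: Saturation and proof of Theorem 4.1.* Let $\mathcal T$ be the set of $Y\in V$ with the following property: every $U_0\in V$ can be steered arbitrarily close to $U_0+Y$ in arbitrarily short time. This set is closed in $V$ and stable under addition. Hence $\mathcal L=\{Y:\mathbb RY\subset\mathcal T\}$ is a closed subspace.

To check that a field belongs to $\mathcal T$, it suffices to start from $U_0\in H^2$. Indeed, the uncontrolled solution is continuous in $V$ and lies in $H^2$ at almost every time. So (4.1) with $Y=0$ shows that $\mathcal L$ contains the range of $G$.

Let $Y\in\mathcal L$ be a trigonometric polynomial. Steer $U_0$ close to $U_0+\delta^{-1/2}Y$, run without control for a time $\delta$, and then steer by $-\delta^{-1/2}Y$. By (4.1) and the continuity of $S_\delta$, we get $-B(Y,Y)\in\mathcal T$.

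Now let $g$ lie in the range of $G$ with $B(g,g)=0$. Apply the last statement to $\varepsilon^{-1}g+\varepsilon aY$, where $a\in\mathbb R$. It gives

$$
-a\mathfrak B(g)Y-\varepsilon^2a^2B(Y,Y)\in\mathcal T .
$$

Letting $\varepsilon\to0$, we find $\mathfrak B(g)Y\in\mathcal L$. This applies to the real and imaginary parts of each $\Gamma\in\mathcal G$. So the complexification of $\mathcal L$ contains every word, and $\mathcal L=V$ by Lemma 3.3. ∎

### 4.2. Irreducibility

*Proof of Proposition 4.2.* We first reach a compact set. Let $\mathcal K\subset C([0,2];\mathbb R^d)$ be compact and of positive Wiener measure, and extend its paths by constants. Take $\omega\in\mathcal K$ and $\|U_0\|\le R$.

The energy inequality (A.1) gives a time in $[0,1]$ at which $\|U\|_1\le C_R$. Restarting there and using Proposition 2.1, we find a time in $[1,2]$ at which $\|U\|_2\le C_R'$. Hence $U(2)$ belongs to

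$$
K_R=\big\{S_{2-t}\big(Y,\omega(t+\cdot)-\omega(t)\big):t\in[1,2],\ \|Y\|_2\le C'_R,\ \omega\in\mathcal K\big\}.
$$

This set is compact in $V$, as a continuous image of a compact set.

By Lemma 2.2 with $\sigma=0$, there is $r_1>0$ such that

$$
\|S_{T_1}(Y,\omega)-U_*\|_{1,\sigma_*}<r\qquad\text{whenever }\|Y\|_1<r_1\text{ and }\|\omega\|_\infty<r_1. \tag{4.2}
$$

Choose $r_2,s>0$ such that $\|S_t(Y,0)\|_1<r_1$ for $\|Y\|_1<r_2$ and $t\le s$. These numbers do not depend on $R$.

By Theorem 4.1, each $Y\in K_R$ can be steered into $\{\|\cdot\|_1<r_2\}$ within time $s$. Holding the path constant afterwards, we get $\omega_Y$ with $\|S_s(Y,\omega_Y)\|_1<r_1$. This inequality persists in a neighbourhood of $(Y,\omega_Y)$. Finitely many such neighbourhoods cover $K_R$, and Wiener measure charges every open set of paths. Therefore

$$
\inf_{Y\in K_R}\mathbb P\big(\|S_s(Y,\beta)\|_1<r_1\big)>0 .
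$$

The Markov property and (4.2) give the result with $T_2=2+s+T_1$. ∎

## 5. Exponential mixing for the primitive equations

We use the following form of Harris' theorem.

**Theorem 5.1** ([HMS, Theorem 1.5]). *Let $P_t$ be a Markov semigroup on a Polish space, and let $\mathcal V\ge0$ be a measurable function with $P_t\mathcal V\le Ce^{-ct}\mathcal V+C$. Suppose that for every $R$ there are $t,\varepsilon>0$ such that*

$$
\|P_t(x,\cdot)-P_t(y,\cdot)\|_{TV}\le1-\varepsilon\qquad\text{whenever }\mathcal V(x),\mathcal V(y)\le R .
$$

*Then there is a unique invariant probability measure $\mu_*$, and $\|P_t(x,\cdot)-\mu_*\|_{TV}\le C'e^{-\lambda t}(1+\mathcal V(x))$ for some $C',\lambda>0$.*

*Proof of the Main Theorem.* We take $\mathcal V(U)=\|U\|^2$ on $V$.

1. *Lyapunov function.* This is (2.4).

2. *Overlap.* Choose $0<r<\eta/2$ with $2C_*r\le p_*/2$. The set $D=\{\|U-U_*\|_{1,\sigma_*}<r\}$ lies in $\mathcal O$. By Proposition 3.2, the transition probabilities at time $T$ from any two points of $D$ are at distance at most $1-p_*/2$.

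3. *Irreducibility.* By Proposition 4.2, a solution starting in $\{\|U_0\|\le R\}$ lies in $D$ at time $T_2$ with probability at least some $p_R>0$.

Run two such solutions independently up to time $T_2$. The Markov property gives

$$
\|P_{T_2+T}(U_0,\cdot)-P_{T_2+T}(U_0',\cdot)\|_{TV}\le1-\tfrac12p_*p_R^2\qquad\text{for }\|U_0\|,\|U_0'\|\le R .
$$

Theorem 5.1 yields the unique invariant measure and the exponential estimate.

Finally, let $U_0\in\operatorname{supp}\mu_*$, and let $D'\subset V$ be open and nonempty. By Theorem 4.1 and continuity, there is $t>0$ such that $P_t(\cdot,D')>0$ on a neighbourhood of $U_0$. Invariance gives $\mu_*(D')>0$. ∎

## Appendix

### A. Estimates for the primitive equations

*Proof of (2.2).* We bound Fourier coefficients by their moduli. Since $e^{\sigma|\cdot|}$ is submultiplicative, it is then enough to treat $\sigma=0$.

The bound on $A_1$ holds mode by mode, because $\Pi$ removes $z$-independent gradients. The term $v\cdot\nabla U'$ is bounded using $H^1\subset L^6$ and $H^{1/2}\subset L^3$.

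For the vertical term, $\hat w(k,0)=0$ and $|\hat w(k,m)|\le|k||\hat v(k,m)|/|m|$. Thus

$$
\sum_m|\hat w(k,m)|\le a(k):=C|k|\,\|\hat v(k,\cdot)\|_{\ell^2}.
$$

Put $b(k)=\|m\,\hat U'(k,m)\|_{\ell^2_m}$. Young's inequality in $m$ gives $\|w\partial_zU'\|\le C\|a*b\|_{\ell^2(\mathbb Z^2)}$. The embedding $H^{1/2}(\mathbb T^2)\subset L^4(\mathbb T^2)$ bounds this by $C\|v\|_{3/2}\|U'\|_{3/2}$.

The last estimate in (2.2) holds because the Fourier coefficients of $U$, of its first derivatives and of $w(v)$ have $\ell^1$ norm at most $C\|U\|_3$. ∎

*On Proposition 2.1.* For results of this type, see [GH, DGTZ]. We recall how the form used here follows from the deterministic theory.

The input is the estimate of Cao and Titi [CT]; see [PTZ] for the periodic setting. It concerns the velocity equation without temperature or rotation, with a source $h\in L^2(0,T;L^2)$. The norm of a strong solution in $L^\infty H^1\cap L^2H^2$ is bounded in terms of $T$, the $H^1$ norm of the initial datum and $\|h\|_{L^2L^2}$.

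Put $Z=G\omega$ and $Y=U-Z$. By (2.3),

$$
\frac d{dt}(Y,Y)_*+c\|Y\|_1^2\le C\big(1+(Y,Y)_*\big), \tag{A.1}
$$

where $C$ depends on $\|\omega\|_\infty$. Hence

$$
F-AZ-A_1Y-\mathfrak B(Z)Y-B(Z,Z)
$$

is bounded a priori in $L^2L^2$. Treat it as a source term. The Cao–Titi estimate then bounds the velocity component of $Y$ in $L^\infty H^1\cap L^2H^2\subset L^4H^{3/2}$.

The $H^1$ bound for the temperature follows from (2.2) and Gronwall's lemma, with the integrable weight $\|v\|_{3/2}^4$. The same estimate, applied to a difference of solutions, gives uniqueness and continuous dependence. Together with local existence, these bounds give the proposition.

*Proof of Lemma 2.2.* Let $Y=U-G\omega$ and $\hat Y(t)=e^{(\sigma+\nu_0t/2)\Lambda}Y(t)$. Then

$$
\partial_t\hat Y+\Big(A_0-\frac{\nu_0}2\Lambda\Big)\hat Y=e^{(\sigma+\nu_0t/2)\Lambda}\big(F-AG\omega-A_1Y-B(Y+G\omega,Y+G\omega)\big).
$$

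Since $\Lambda\ge1$, we have $A_0-\frac{\nu_0}2\Lambda\ge\frac{\nu_0}2\Lambda^2$. Let $\mathcal Y=C([0,T];H^1)\cap L^2(0,T;H^2)$. By the linear energy estimate and (2.2), the associated Duhamel map $\mathcal D$ satisfies

$$
\|\mathcal D\hat Y\|_{\mathcal Y}\le C\big(\|U_0\|_{1,\sigma}+\|\omega\|_\infty+\sqrt T\big)+C\big(\sqrt T+\|\omega\|_\infty\big)\|\hat Y\|_{\mathcal Y}+C\|\hat Y\|_{\mathcal Y}^2,
$$

together with the corresponding bound for differences. The constant is independent of $\sigma\le\sigma_0/2$ and of $T\le\min(1,\sigma_0/\nu_0)$.

For small $\eta$ and $T_0$, the map $\mathcal D$ is therefore a contraction on a small ball, and its fixed point obeys the stated bound. The Picard iterates are polynomial in $(U_0,\omega)$ and converge uniformly. Their limit is thus holomorphic. ∎

### B. Propagation of smallness

The following classical fact is included for completeness.

**Lemma B.1.** *For each $k\ge1$ there are $K>1$ and $\vartheta,C>0$ with the following property. Let $\Phi$ be holomorphic and bounded by $1$ on the polydisc of radius $K$ in $\mathbb C^k$. If $|\Phi|\le\varepsilon\le1$ on a set $E\subset[-1,1]^k$ of Lebesgue measure at least $1$, then $|\Phi|\le C\varepsilon^\vartheta$ on the closed unit polydisc $\mathbb D^k$.*

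*Proof.* The Remez inequality of Brudnyi and Ganzburg [BG] states that a real polynomial $P$ of degree at most $m$ satisfies

$$
\sup_{[-1,1]^k}|P|\le\big(4k2^k/|E|\big)^m\sup_E|P| .
$$

Combine it with Bernstein's growth estimate in each variable. We obtain $C_1=C_1(k)\ge1$ such that $\sup_{\mathbb D^k}|P|\le C_1^m\sup_E|P|$ for all complex polynomials of degree at most $m$.

Take $K=4C_1$, and let $P$ be the Taylor polynomial of $\Phi$ of degree $m$. Cauchy's estimates give $|\Phi-P|\le2^k(2/K)^m$ on $\mathbb D^k$. Hence

$$
\sup_{\mathbb D^k}|\Phi|\le C_1^m\varepsilon+2^{k+1}2^{-m}.
$$

Choosing $m=\lfloor\log(1/\varepsilon)/\log(2C_1)\rfloor$ proves the lemma. ∎
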